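# Critical Ising interfaces on Riemann surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benoist and Hongler proved that the interfaces of the critical Ising model converge to nested CLE₃ in a simply connected planar Jordan domain. We remove the restriction on topology. On every compact Riemann surface, with or without boundary, the collection of all interfaces converges to a conformally invariant limit. This includes the non-contractible interfaces on tori, on surfaces of higher genus and in multiply connected domains. The limit is the unique loop ensemble with the local conditional laws of CLE₃. As a consequence, spin correlations have conformally covariant scaling limits in every genus.

## 1. Introduction

### 1.1 Previous results

Benoist and Hongler [BH] proved that the critical square-lattice Ising loops in a Jordan domain with + boundary conditions converge to nested CLE₃. Köhler-Schindler and Lehmkuehler [KL] gave a second proof and extended the result to other colourings of FK clusters in the plane. Extensions to other planar lattices are discussed by Chelkak and Wei [CW].

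For other topologies, the closest results are these.

- Izyurov [I] proved convergence of initial segments of interfaces started at marked boundary points of multiply connected planar domains. See also Chelkak, Hongler and Izyurov [CHI2].
- Correlation functions converge in finitely connected planar domains [CHI2] and on tori (Bayraktaroglu and Izyurov [BI]).
- In the continuum, simple CLEs were constructed on the sphere by Kemppainen and Werner [KW] and in doubly connected domains by Sheffield, Watson and Wu [SWW].

To our knowledge, convergence of the full Ising loop ensemble was not known in an annulus or on a torus, and convergence of spin correlations was not known in genus at least two.

### 1.2 Setting

Let $S$ be a compact Riemann surface with an auxiliary Riemannian metric. A **domain** is a nonempty connected open set $\Omega\subset S$ whose closure is a topological surface with boundary $\partial\Omega$, together with a sign $\pm$ for each component of $S\setminus\Omega$. Thus $\partial\Omega$ consists of finitely many disjoint Jordan curves, with no smoothness assumed. We allow $\Omega=S$. Every compact bordered Riemann surface, with any sign on each boundary curve, arises in this way.

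A **critical lattice** of mesh $\delta$ is $\delta\mathbb Z^2$ with coupling $\frac12\log(1+\sqrt2)$ on each edge, where each face is cut by a deterministic diagonal of coupling $0$. The diagonals do not affect the spins. They only say how interfaces turn at ambiguous faces.

A **discretization** of $\Omega$ consists of finite triangulations $T_n$ of $S$, with couplings $J_e\in[0,\infty)$ and maximal triangle diameter tending to $0$, and of vertex sets $\Lambda_n$, such that:

- **(D1)** There is a finite set $P\subset\Omega$ with the following property. Every point of $\overline\Omega\setminus P$ has a neighbourhood with topological embeddings $\psi_n$ into $\mathbb C$ that converge uniformly to a conformal coordinate and, for large $n$, carry $T_n$ to a piece of a critical lattice.
- **(D2)** For each compact subset of $\Omega$, all its vertices lie in $\Lambda_n$ for large $n$. For each compact subset of $S\setminus\overline\Omega$, none do for large $n$.

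Nothing further is assumed at the *singular points* $P$.

The spins $\sigma_n$ have law proportional to $\exp(\sum J_{xy}\sigma_x\sigma_y)$, with each spin outside $\Lambda_n$ pinned to the sign of the nearest component of $S\setminus\Omega$. The interfaces cross the edges whose endpoints disagree. They form a collection $\Gamma_n$ of disjoint simple loops, oriented with $+$ on the left.

We use the topology of [BH]. The space $\mathcal X$ consists of countable collections of nonconstant oriented loops in $S$, with multiplicity, having finitely many loops above each positive diameter. The distance $d_{\mathcal X}$ is the infimum of those $\varepsilon$ for which there is a partial matching such that matched loops are uniformly $\varepsilon$-close up to reparametrization, and unmatched loops have diameter at most $\varepsilon$. This space is Polish.

### 1.3 New results

**Theorem 1.** For every domain $\Omega$ there is a law $\mathrm{CLE}_3(\Omega)$ on $\mathcal X$ with the following properties.

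1. For every discretization of $\Omega$, the collection $\Gamma_n$ converges in law to $\mathrm{CLE}_3(\Omega)$ for $d_{\mathcal X}$.
2. Almost surely its loops are simple, pairwise disjoint and disjoint from $\partial\Omega$.
3. A homeomorphism $\overline\Omega\to\overline{\Omega'}$ that is conformal in $\Omega$ and preserves the boundary signs maps $\mathrm{CLE}_3(\Omega)$ to $\mathrm{CLE}_3(\Omega')$.
4. It is the unique law that is Gibbs in $S$, in the sense of Section 2.

For a planar Jordan domain the limit is the usual nested CLE₃. This is the theorem of [BH], which we use as an input. New cases include:

- finitely connected planar domains bounded by Jordan curves, with either sign on each curve;
- discrete tori $\mathbb Z^2/(\omega_n\mathbb Z+\omega_n'\mathbb Z)$ with $|\omega_n|\to\infty$ and $\omega_n'/\omega_n\to\tau$, $\operatorname{Im}\tau>0$;
- subdivisions of square-tiled surfaces of any genus.

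For tori, identify the surface real-linearly with $\mathbb C/(\mathbb Z+\tau\mathbb Z)$. Then (D1) holds along any subsequence on which $\omega_n/|\omega_n|$ converges, and the limit is the same for all of them.

On a closed surface, the multiset of free homotopy classes of the non-contractible loops is a locally constant function on $\mathcal X$. Its law therefore converges in total variation to a conformally invariant limit.

**Theorem 2.** Fix a discretization, distinct points $x_1,\dots,x_k\in\Omega\setminus P$, and vertices $x_{i,n}\to x_i$. Let $\delta_{i,n}$ and $\psi^{(i)}$ be the mesh and the limiting coordinate given by (D1) at $x_i$. Then
$$\lim_{n\to\infty}\ \prod_i\delta_{i,n}^{-1/8}\ \mathbb E\Big[\prod_i\sigma_n(x_{i,n})\Big]$$
exists and depends only on the conformal type of $\Omega$ with these points and coordinates. Replacing $\psi^{(i)}$ by $g\circ\psi^{(i)}$ multiplies it by $|g'(\psi^{(i)}(x_i))|^{-1/8}$. Formula (6) expresses it in terms of $\mathrm{CLE}_3(\Omega)$.

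We do not treat free boundary conditions or sign changes along a boundary curve.

### 1.4 Method

Conditional independence need not survive a weak limit. Our main step, Proposition 7, shows that the Ising Markov property does survive: microscopic information on one side of a cut affects the other side only through the macroscopic loops. It plays the role of the Schramm–Smirnov gluing theorem for percolation [SS]. Its proof uses a partial exploration like those of [MSW, AMY], and the two-replica cluster swapping of [CMR, S].

It follows that subsequential limits are Gibbs. We then use the Ding–Song–Sun inequality [DSS] to prove a Harnack inequality for Gibbs laws. A classical subtraction argument turns this into uniqueness.

Throughout, $\asymp$ means equality up to a bounded positive factor, and $A\Subset B$ means $\overline A\subset B$.

## 2. Local σ-fields and Gibbs laws

For a Jordan domain $D$ with a sign, let $\mu_D$ be the law of nested CLE₃ in $D$. The loops are oriented alternately by nesting level, and the outermost ones are clockwise when the sign is $+$. We use the following standard facts [SW]. These laws are conformally invariant. The loops are simple, disjoint and contained in $D$. A fixed point of $D$ almost surely lies on no loop and is surrounded by infinitely many.

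Parametrize loops periodically and without intervals of constancy. An **arc** of $\Gamma\in\mathcal X$ is the restriction of a loop to a compact interval. A **multiple point** is a point visited twice, either by two loops or by one loop within a period.

Let $\mathcal A(\Gamma)$ consist of the arcs of $\Gamma$ and all constant curves. It is closed in the space of oriented curves modulo reparametrization. For a curve $\gamma$ and $r>0$, put
$$\varphi_{\gamma,r}(\Gamma)=\big(r-\operatorname{dist}(\gamma,\mathcal A(\Gamma))\big)_+ .$$
This function is 1-Lipschitz. Call the closed $r$-neighbourhood of $\gamma$ its *support*.

For open $O\subset S$, let $\mathcal F(O)$ be generated by the $\varphi_{\gamma,r}$ supported in $O$. It is countably generated and records exactly the arcs contained in $O$. A **cylinder function** in $O$ is a bounded continuous function of finitely many such generators. For large $n$, its value at $\Gamma_n$ depends only on the spins in $O$.

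By Blackwell's theorem, countably generated sub-σ-fields of a standard Borel space coincide if they have the same atoms. If there is no multiple point in $O\cap O'$, a curve in $O\cup O'$ is an arc exactly when its subcurves in $O$ and in $O'$ are arcs. So for laws with no multiple points in $O\cap O'$, up to null sets,
$$\mathcal F(O\cup O')=\mathcal F(O)\vee\mathcal F(O').\tag{1}$$
For laws with no multiple points at all, $\mathcal F(S)$ is likewise the Borel σ-field.

We also use the following fact.

**(J)** A monotone one-parameter family of σ-fields on a standard probability space is continuous, up to null sets, at all but countably many parameters.

Indeed, for each $f$ in a countable dense subset of $L^2$, the norm of the conditional expectation of $f$ is monotone in the parameter.

A **window** for $\Omega$ is a pair $(D,N)$, where $D\subset\Omega$ is a signed Jordan domain and $N\subset S$ is open, such that:

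- $\overline D\cup\overline N$ lies in a coordinate chart;
- $D$ and $\Omega$ coincide, exterior signs included, on a neighbourhood of $\overline N$.

We say the window is contained in a set if $\overline D\cup\overline N$ is. Every point of $\overline\Omega$ lies in $N$ for arbitrarily small windows.

**Definition.** Let $G\subset S$ be open. A law $\nu$ on collections of loops in $\overline\Omega$ is **Gibbs in $G$** if almost surely there is no multiple point in $G$, and every point of $G\cap\overline\Omega$ has a neighbourhood in $G$ in which all windows $(D,N)$ satisfy:

- **(G1)** $\nu\ll\mu_D$ on $\mathcal F(N)$.
- **(G2)** For compact $K\subset N$ and bounded $\mathcal F(N)$-measurable $f$,
$$\nu[f\mid\mathcal F(S\setminus K)]=\mu_D[f\mid\mathcal F(N\setminus K)]\qquad\nu\text{-a.s.}$$

The right side is well defined $\nu$-almost surely by (G1). The definition is local, and its integrated form is linear in $\nu$. It is also invariant under the maps in Theorem 1(3), because the $\mu_D$ are conformally invariant and only $N\cap\overline\Omega$ matters.

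## 3. Lattice estimates

Besides standard monotonicity and the Edwards–Sokal coupling, we use three results about the lattice model.

**(I1) Planar convergence** [BH, §3.1, the theorem and the remark after it]. Take square-lattice domains whose boundary circuits converge uniformly to the boundary of a Jordan domain $D$, with + boundary conditions. An *Ising loop* is an edge-simple dual loop with $+$ on its left and $-$ on its right. It is *leftmost* if it follows a nearest-neighbour $+$ circuit, and *rightmost* if it follows a nearest-neighbour $-$ circuit. The leftmost loops converge in law to $\mu_D$. For each $\varepsilon>0$, with probability tending to one, every Ising loop of diameter above $\varepsilon$ is uniformly $\varepsilon$-close to a leftmost loop. The same statements hold for rightmost loops.

**(I2) The Ding–Song–Sun inequality** [DSS, Theorem 1.1]. For a finite ferromagnetic Ising model with an arbitrary external field $g$, and vertices $a\ne b$,
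$$\langle\sigma_b\mid\sigma_a=+\rangle_g-\langle\sigma_b\mid\sigma_a=-\rangle_g\le2\langle\sigma_a\sigma_b\rangle_0 .$$

**(I3) RSW** [DHN]. For critical FK-Ising percolation on $\mathbb Z^2$, with any boundary conditions, a square annulus of ratio 2 contains a dual circuit around its hole with probability at least a constant $c_0>0$.

Given two spin configurations $\sigma,\sigma'$, call a path of edges with positive coupling **discordant** if $\sigma$ is constant on it and $\sigma'=-\sigma$ on it.

**Lemma 3 (swapping).** Let $\sigma,\sigma'$ be independent Ising configurations on the same finite weighted graph, pinned to arbitrary values on sets $R,R'$. For any vertex set $L$, the total variation distance between the laws of $\sigma_L$ and $\sigma'_L$ is at most the probability of a discordant path from $L$ to $R\cup R'$.

*Proof.* Put $m=(\sigma+\sigma')/2$ and $\xi=(\sigma-\sigma')/2$. Then
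$$\sigma_x\sigma_y+\sigma'_x\sigma'_y=2m_xm_y+2\xi_x\xi_y.$$
Given $m$ and the values of $\xi$ on $R\cup R'$, the field $\xi$ is therefore a pinned Ising model on $\{m=0\}$ with couplings $2J$. Sample its Edwards–Sokal clusters, and flip all clusters that avoid $R\cup R'$.

This preserves the joint law. It also preserves the event that no cluster joins $L$ to $R\cup R'$, and on that event it exchanges $\sigma_L$ and $\sigma'_L$. Paths within a cluster are discordant. ∎

**Lemma 4 (mixing under arbitrary pinning).** Fix a discretization and disjoint compact sets $A,B\subset S$. Pin, to arbitrary values, any vertex set containing all vertices outside $\Lambda_n\cup A\cup B$. For large $n$, uniformly in the pinning and in $\alpha,\beta$,
$$\mathbb P(\sigma_A=\alpha,\ \sigma_B=\beta)\asymp\mathbb P(\sigma_A=\alpha)\,\mathbb P(\sigma_B=\beta).$$

*Proof.* Delete the pinned vertices and replace them by external fields. We may assume that $A$ and $B$ still contain vertices. The joint law $p(\alpha,\beta)$ is log-supermodular, being a marginal of a log-supermodular law. Hence
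$$I(\alpha,\beta)=\log\frac{p(\alpha,\beta)\,p(-,-)}{p(\alpha,-)\,p(-,\beta)}$$
is increasing in both arguments, and $0\le I\le I(+,+)=:4j$. Since $p$ is a product function times $e^I$, the claim holds with factor $e^{8j}$. It remains to bound $j$.

Contract $A$ and $B$ to vertices $a$ and $b$. The law of their two spins is proportional to $\exp(j\sigma_a\sigma_b+h_a\sigma_a+h_b\sigma_b)$ for some $h_a,h_b$. Add the field $-h_b$ at $b$. Then (I2) gives
$$\tanh j\le q:=\langle\sigma_a\sigma_b\rangle_0 .$$

By FK monotonicity, $q$ is at most the probability, for the FK model on $T_n$ with $A\cup B$ wired, of an open path from $A$ to $B$ whose intermediate vertices lie in $\Lambda_n$. Choose a level set of $\operatorname{dist}(\cdot,A)$ that separates $A$ from $B$ and avoids $P$. Cover its intersection with $\overline\Omega$ by the interiors of $m$ small squares, whose concentric triples lie in charts from (D1) and avoid $A\cup B$.

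For large $n$, any such path crosses the annulus around one of these squares. By (I3) and FKG, $q\le1-c_0^m$. ∎

The constant in Lemma 4 depends only on the number $m$ of squares.

**Lemma 5.** Let $D\subset\mathbb C$ be a Jordan domain, and let $\Lambda_n$ be subsets of critical lattices of vanishing mesh that satisfy (D2). Then $\Gamma_n\to\mu_D$ in law.

*Proof.* By symmetry take the sign $+$. We need to reconcile our turning rule and our approximation of $D$ with (I1).

*The turning rule.* First take domains as in (I1). Pass to a subsequence and a coupling in which its conclusions hold almost surely, with leftmost loops converging to $\Gamma$. Each of our loops is within a vanishing distance of an Ising loop. So each macroscopic one is close to a loop of $\Gamma$. We show that each $\ell\in\Gamma$ is approximated exactly once.

By (I1), there are nearest-neighbour $+$ and $-$ circuits that both converge to $\ell$. One of our loops separates them. It surrounds one of them and passes between them, so it is macroscopic and its limit meets $\ell$. By disjointness the limit is $\ell$.

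Suppose two of our loops converge to $\ell$, and fix $z$ inside $\ell$. The loops around $z$ alternate in orientation, so a loop of the opposite orientation lies between these two. Its limit is a loop of $\Gamma$ whose trace lies in $\ell$ but whose orientation is opposite. This is impossible.

*The approximation.* For general $\Lambda_n$, choose domains as in (I1) whose interiors contain $\Lambda_n$. These can be obtained from level lines of the exterior Riemann map of $D$. Let $\sigma'_n$ be the + model in these domains.

In $\sigma'_n$, a path of $-$ spins, with diagonal steps allowed, is enclosed by a leftmost loop. So the probability that such a path has diameter at least $\varepsilon$ and comes within $r$ of $\mathbb C\setminus D$ tends to zero as $n\to\infty$ and then $r\to0$. By monotonicity the same holds for $\sigma_n$.

Every loop is lined by such a path. Hence, with probability close to one, the loops above a given diameter stay in a fixed compact set $L\subset D$ in both models. A discordant path from $L$ to a pinned vertex is a macroscopic $-$ path in one of the two models, and it comes within $o(1)$ of $\mathbb C\setminus D$. By Lemma 3, the laws of the spins in any compact subset of $D$ therefore differ by $o(1)$ in total variation. The two limits agree. ∎

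**Lemma 6.** Fix a discretization of $\Omega$, and let $(D,N)$ be a window contained in a neighbourhood from (D1).

(a) There is a discretization of $D$ on the same triangulations that agrees with that of $\Omega$ near $\overline N$ and whose interfaces converge to $\mu_D$. We call it the *$D$-model*.

(b) If $N'\supset\overline N$ is open, the conditional law of the spins in $N$, given those outside $N'$, is within constant factors of their law in the $D$-model, for large $n$.

(c) The sequence $\Gamma_n$ is tight. Under any subsequential limit $\nu$, the loops lie in $\Omega$, their union is dense in $\Omega$, and there is no multiple point outside $P$. Moreover, if $\overline O\cap\overline N=\emptyset$, then
$$\nu[fg]\le C\,\mu_D[f]\,\nu[g]\tag{2}$$
for all nonnegative $\mathcal F(N)$-measurable $f$ and $\mathcal F(O)$-measurable $g$.

*Proof.* (a) Take a small neighbourhood $N'$ of $\overline N$. Declare free the vertices of $\Lambda_n$ in $N'$ and the vertices of $D$ outside $N'$. Apply Lemma 5 through $\psi_n$.

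(b) We may shrink $N'$. Apply Lemma 4 with $A=\overline N$ and $B=S\setminus N'$, pinning only the vertices of $N'\setminus\Lambda_n$. It shows that all conditional laws in $A$ given the spins in $B$ are comparable.

(c) By the Aizenman–Burchard compactness criterion [AB], it suffices to show, for each $\varepsilon$, tightness of the maximal total number of non-overlapping arcs of diameter at least $\varepsilon$. Each such arc has a subarc, of diameter bounded below, well inside one of finitely many windows avoiding $P$. The number of these subarcs is tight by (a) and (b).

By (b), we can reweight the $D$-model by a bounded density and couple it to agree with $\sigma_n$ in $N$. Limits of the reweighted model are absolutely continuous with respect to $\mu_D$. In a joint limit, the two collections have the same arcs in $N$, counted with multiplicity. This gives the almost sure properties.

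Finally, (b) gives (2) for cylinder functions, and (2) follows in general by density. ∎

## 4. The Markov property survives the limit

**Proposition 7.** Consider two discretized domains on the same triangulations, possibly equal. Suppose the domains, the free vertices and the pinned values coincide in an open set $M$ that contains no singular point. Sample $\sigma_n$ from one of the two models according to a fair coin $\iota$.

Let $K\subset V\Subset M$, with $K$ compact and $V$ open. Let $Y_n$ be uniformly bounded functions of $\iota$ and of the spins outside $V$. If $(\Gamma_n,Y_n)\to(\Gamma,Y)$ in law along a subsequence, then
$$\mathbb E[Y\mid\mathcal F(M)]\quad\text{is }\mathcal F(M\setminus K)\text{-measurable.}$$

*Proof.* We explore the interfaces from the outside of $V$ and stop before reaching $K$. We then show that two explorations which agree macroscopically leave asymptotically the same conditional law.

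**Step 1: the exploration.** Choose a smooth $\rho:S\to[0,1]$ equal to $0$ on $K$ and to $1$ outside $V$.

For $0<t<u<1$, let $\mathcal G_t$ be generated by those $\varphi_{\gamma,r}$ that are supported in $M\cap\{\rho>t\}$ and for which the closed $r$-ball about some point of $\gamma$ lies in $\{\rho>u\}$. It records the arcs in $M\cap\{\rho>t\}$ that meet $\{\rho>u\}$. In particular $\mathcal G_t\subset\mathcal F(M\setminus K)$.

Choose $u$, and then $t$, so that:

- $u$ is a regular value of $\rho$;
- almost surely, neither $t$ nor $u$ is a local extreme value of $\rho$ along a loop;
- $\mathcal G_t=\bigcap_{t'<t}\mathcal G_{t'}$ up to null sets.

Almost every choice works. The first condition is Sard's theorem and the third is (J). The second follows from Fubini's theorem, since a continuous function on a circle has only countably many local extreme values.

Call a maximal arc in $\{\rho\ge t\}$ **explored** if it meets $\{\rho\ge u\}$. It may be an entire loop. By our choices, it meets $\{\rho>u\}$ and its interior lies in $\{\rho>t\}$. The endpoints of explored arcs are called **tips**. There are finitely many tips. Beyond each tip, the loop enters $\{\rho<t\}$ arbitrarily soon.

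Let $E$ be the union of $\{\rho\ge u\}$ and the explored arcs. It is closed and $\mathcal G_t$-measurable.

On the lattice, reveal $\iota$ and the spins in $\{\rho\ge u\}$. Then follow each interface that crosses an edge with both endpoints in that set. Follow it in both directions, one triangle at a time, until it closes up or reaches $\{\rho\le t\}$. Let $R_n$ be the set of revealed vertices.

Given this exploration, the remaining spins form a pinned Ising model. The exploration determines $Y_n$ and, for large $n$, any fixed generator of $\mathcal G_t$. Our choices of $t$ and $u$ imply that $R_n\to E$ in Hausdorff distance whenever $\Gamma_n\to\Gamma$ almost surely.

**Step 2: two copies.** Choose increasing finite partitions $\pi_k$ generating $\mathcal G_t$, by thresholding its generators at values that are not atoms of their laws. Sample two copies of $(\iota,\sigma_n)$ that lie in the same cell of $\pi_k$ and are conditionally independent given that cell. Primes denote the second copy.

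Let $n\to\infty$ and then $k\to\infty$. Testing against product functions and using martingale convergence gives
$$(\Gamma_n,Y_n,\Gamma'_n)\longrightarrow(\Gamma,Y,\Gamma'),$$
where, given $(\Gamma,Y)$, the law of $\Gamma'$ is the conditional law of $\Gamma$ given $\mathcal G_t$. In particular, $\Gamma$ and $\Gamma'$ have the same set $E$ and the same explored arcs in $M$.

Now let $k=k(n)\to\infty$ so slowly that this convergence persists and the exploration determines the cell. Given the two explorations, $\sigma_n$ and $\sigma'_n$ are then independent pinned Ising models.

We claim that for every compact $L$ and every $\varepsilon>0$,
$$\mathbb P\big(\operatorname{dist}(L,R_n)\ge\varepsilon\text{ and a discordant path joins }L\text{ to }R_n\cup R'_n\big)\to0.\tag{3}$$
Steps 3 and 4 prove this claim.

**Step 3: nothing escapes from a tip.** Enumerate the tips $\mathcal G_t$-measurably, and let $x$ be one of them. Near $x$, the loop of $\Gamma$ through $x$ is a simple arc with a left and a right side. The same holds for $\Gamma'$.

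Let $H_x$ be the event that there are arbitrarily small nondegenerate continua that meet $E$ exactly in $x$, lie in the closed left side for $\Gamma$, and lie in the closed right side for $\Gamma'$. Let $H'_x$ be the same event with the two copies exchanged. These events are analytic, hence measurable after completion. We show that they have probability zero.

For $t'<t$ and bounded $f,g$,
$$\mathbb E[f(\Gamma)g(\Gamma')\mid\mathcal G_{t'}\otimes\mathcal G_{t'}]=\mathbb E[f\mid\mathcal G_{t'}](\Gamma)\ \mathbb E[g\mid\mathcal G_{t'}](\Gamma').$$
As $t'\uparrow t$, the right side converges to a function of the common $\mathcal G_t$-data. Products span a dense subspace of $L^2$. So an event measurable for every $\mathcal G_{t'}\otimes\mathcal G_{t'}$ is determined by the common data.

This applies to $H_x$, which depends only on the germs of the two loops at $x$. The two copies are exchangeable given the common data, so $H_x=H'_x$ almost surely.

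Suppose both events occur, with continua $\alpha$ and $\alpha'$. By the Schoenflies theorem, there is a topological disc $\Delta$ about $x$ in which the loop of $\Gamma$ is a diameter and $E$ is a radius $\beta$. Take it so small that $\alpha$ and $\alpha'$ both leave it. Choose a smaller disc $\Delta'\subset\Delta$ that straightens the loop of $\Gamma'$ in the same way.

Suppose a point $z\in\Delta'$ of the loop of $\Gamma$ lies strictly to the left of the loop of $\Gamma'$. Let $U_1$ be the open right half of $\Delta$, and $U_2$ the open left half of $\Delta'$. These connected sets intersect near $z$, and both avoid $\alpha\cup\beta$. They also lie on opposite sides of $\beta$ near a point $b\in\beta\cap\Delta'$ other than $x$.

Hence $U_1\cup U_2\cup\{b\}$ contains a closed curve that crosses $\beta$ exactly once. This curve winds around $x$ inside $\Delta$ and avoids $\alpha$, which is impossible. Using $\alpha'$ in the same way, $z$ cannot lie strictly to the right either.

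So the two loops coincide near $x$. In particular, $\Gamma$ and $\Gamma'$ share a nondegenerate arc in $\Omega\cap\{\rho<t\}$.

Cover that open set by countably many windows $(D,N)$ with $\overline N\subset\{\rho<t\}$. By (2), applied to both models, the conditional law of $\Gamma'$ given $\Gamma$ is absolutely continuous with respect to $\mu_D$ on each $\mathcal F(N)$. Given $\Gamma$, choose a countable dense set of points on each of its loops. Almost surely, $\Gamma'$ avoids all those that lie in $\{\rho<t\}$. So there is no shared arc, and
$$\mathbb P(H_x)=\mathbb P(H'_x)=0.$$

**Step 4: a discordant path would have to come from a tip.** Realize $(\Gamma_n,\Gamma'_n)\to(\Gamma,\Gamma')$ almost surely. Choose $\theta>0$ that is almost surely not the diameter of a loop, with $3\theta$ smaller than each of the following:

- $\varepsilon$ and the injectivity radius of $S$;
- the distance from $\{\rho\le t\}$ to $\{\rho\ge u\}$, and the distance from $\{\rho\le u\}$ to $S\setminus M$;
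- the diameters of the finitely many components of $\{\rho>u\}$ and of the complements of the two domains.

Call a loop *small* if its diameter is less than $\theta$, and *large* otherwise. A small simple loop surrounds a disc of the same diameter.

Let $s_n$ be the spin configuration obtained by erasing the small loops, that is, by flipping the inside of each of them. View it as a locally constant function off the large loops. It equals $+$ immediately to the left of a large loop and $-$ immediately to the right. It agrees with $\sigma_n$ on any monochromatic path of diameter greater than $\theta$. Define $s'_n$ similarly.

Suppose the event in (3) occurs infinitely often. Pass to a subsequence along which $s_n$ and $s_n'$ converge to locally constant functions $s$ and $s'$ off the large loops of $\Gamma$ and $\Gamma'$. Stop the discordant paths when they first hit $R_n\cup R'_n$. We may assume that they converge to a continuum $\alpha\subset\{\rho\le u\}$ joining $L$ to $E$.

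We may also assume that $\sigma_n=+$ on these paths, since the other case is symmetric. Then
$$\alpha\subset Z:=S\setminus\big(\{s=-\}\cup\{s'=+\}\big).$$

Let $y\in E\cap\{\rho\le u\}$ not be a tip. We show that $Z\subset E$ near $y$. There are three cases.

*(i) The point $y$ lies on a large loop of one copy.* Then $y$ is an interior point of a common explored arc. This arc has a tip, or leaves $M$, or is an entire common loop. In each case it belongs to a large loop of both copies. No other large arc passes near $y$. So $s=s'$ on both sides of the arc, and near $y$ the set $Z$ is contained in the arc.

In the other two cases, $s$ and $s'$ are constant near $y$. It suffices to show that the constants agree.

*(ii) The point $y$ is not in $\Omega$.* Both constants equal the pinned sign at nearby exterior points, since no small loop surrounds such points.

*(iii) The point $y$ is in $\Omega$ and on no large loop.* There is a small loop $\ell$ of $\Gamma$ that meets $\{\rho>u\}$ and passes as close to $y$ as we like. Indeed, either $y$ lies on such a loop, or $\rho(y)=u$ and we use the density of the loops.

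Every small loop that surrounds $\ell$ also meets $\{\rho>u\}$, since it cannot surround an entire component of that set. So $\ell$ and the small loops around it are the same in both copies. The value of $s$ on $\ell$ is the sign on the outer side of $\ell$, multiplied by $-1$ for each small loop around $\ell$. The same rule gives $s'$. The constants agree.

Now take a component of $\alpha\setminus E$ that meets $L$. By the boundary bumping theorem, its closure meets $E$. By (i)–(iii), it meets $E$ only at tips. A nondegenerate continuum has arbitrarily small nondegenerate subcontinua through each of its points. Hence $H_x$ occurs for some tip $x$. By Step 3 this has probability zero, which proves (3).

**Step 5: conclusion.** Let $L\subset\{\rho<u\}$ be compact, and let $f$ be a cylinder function in its interior. Let $g$ be a bounded continuous function of finitely many generators of $\mathcal G_t$. Let $\chi$ be continuous on $[0,\infty]$ and zero near $0$.

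Apply Lemma 3 conditionally on both explorations. The vertices of $M\setminus\Lambda_n$ have equal spins in both copies, so a discordant path cannot end at one of them. Thus (3) gives
$$\mathbb E\big[Y_n\,g(\Gamma_n)\,\chi(\operatorname{dist}(L,R_n))\,\big(f(\Gamma_n)-f(\Gamma'_n)\big)\big]\to0.$$
Put $h=g\cdot\chi(\operatorname{dist}(L,E))$, which is $\mathcal G_t$-measurable. In the limit,
$$\mathbb E[Yhf(\Gamma)]=\mathbb E[Yhf(\Gamma')]=\mathbb E\big[\mathbb E[Y\mid\mathcal G_t]\,hf(\Gamma)\big].$$
By bounded convergence we may replace the cutoff by $\mathbf 1_{L\cap E=\emptyset}$.

The functions $g\,\mathbf 1_{L\cap E=\emptyset}\,f$ are closed under multiplication. They determine the explored arcs in $M$ and all arcs in $S\setminus E$. Gluing these at the finitely many tips determines all arcs in $M$. So these functions generate $\mathcal F(M)$, and
$$\mathbb E[Y\mid\mathcal F(M)]=\mathbb E[Y\mid\mathcal G_t].\qquad∎$$

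**Corollary 8.** Every subsequential limit of $\Gamma_n$ is Gibbs in $S\setminus P$.

*Proof.* Take a window as in Lemma 6. Property (G1) follows from (2).

Apply Proposition 7 to the $\Omega$-model and the $D$-model, with $M=N$ and $K\subset V\Subset N$. Take $Y_n=\mathbf 1_{\iota=i}\,g(\Gamma_n)$, where $g$ is a cylinder function in $S\setminus\overline V$. The conclusion says that $(\iota,\mathcal F(S\setminus\overline V))$ is conditionally independent of $\mathcal F(N)$ given $\mathcal F(N\setminus K)$.

By (1), for bounded $\mathcal F(N)$-measurable $f$,
$$\mathbb E[f\mid\iota,\mathcal F(S\setminus K)]=\mathbb E[f\mid\mathcal F(N\setminus K)].$$
The same $\mathcal F(N\setminus K)$-measurable function thus serves as the conditional expectation under both laws. This is (G2). ∎

Now let $\mu=\mu_D$, where $\overline D$ lies in a chart. Put a critical lattice in that chart and complete the triangulation arbitrarily. By Lemma 5, $\mu$ is the limit of a discretization without singular points. In particular, it is Gibbs.

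Call an open set $W$ **tame** if $\mathcal F(W)=\bigcap_{W'\supset\overline W}\mathcal F(W')$ up to $\mu$-null sets, the intersection being over open $W'$. By (J), every compact set has arbitrarily small tame neighbourhoods. The empty set is tame.

**Lemma 9.**

(a) Let $A,B$ be disjoint compact sets and let $W$ be tame. Let $U,V$ be open, with $W\subset U\subset W\cup A$ and $W\subset V\subset W\cup B$. For nonnegative $\mathcal F(U)$-measurable $f$,
$$\mu[f\mid\mathcal F(V)]\asymp\mu[f\mid\mathcal F(W)],$$
with the constant of Lemma 4.

(b) Suppose $h$ is $\mathcal F(O_i)$-measurable for each $i=1,\dots,m$, up to $\mu$-null sets. Then it is $\mathcal F(O)$-measurable for every open $O\supset\bigcap_i\overline{O_i}$.

*Proof.* (a) Let $f,g$ be nonnegative cylinder functions in $U,V$ respectively, and put $Y_n=\mathbb E[f(\Gamma_n)\mid\sigma_W]$. Lemma 4, applied conditionally on $\sigma_W$, gives
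$$\mathbb E[f(\Gamma_n)g(\Gamma_n)]\asymp\mathbb E[Y_n\,g(\Gamma_n)].$$

Take a joint subsequential limit $(\Gamma,Y)$. For open $W'\supset\overline W$, apply Proposition 7 with $M=S$, the compact set $S\setminus W'$ and the open set $S\setminus\overline W$. It shows that $\mathbb E[Y\mid\Gamma]$ is $\mathcal F(W')$-measurable. By tameness it is $\mathcal F(W)$-measurable. Testing against cylinder functions in $W$ identifies it as $\mu[f\mid\mathcal F(W)]$.

Hence $\mu[fg]\asymp\mu\big[\mu[f\mid\mathcal F(W)]\,g\big]$. This extends to all nonnegative $f,g$ by density.

(b) For $m=2$, choose a tame $W$ with $\overline{O_1}\cap\overline{O_2}\subset W\subset O$. Apply (a) with $U=O_1\cup W$, $V=O_2\cup W$ and $f=\mathbf 1_{h>c}$. It gives $f\asymp\mu[f\mid\mathcal F(W)]$. So $\{h>c\}$ is the event that this conditional expectation is positive, and it belongs to $\mathcal F(W)$.

For larger $m$, use induction with a small enough neighbourhood of $\bigcap_{i<m}\overline{O_i}$. ∎

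## 5. Uniqueness of Gibbs laws

Given two laws $\nu,\nu'$, call a compact set **good** if it has an open neighbourhood $O$ such that $\nu\asymp\nu'$ on $\mathcal F(O)$. The empty set is good.

**Lemma 10 (Harnack inequality).** Suppose $\nu,\nu'$ are Gibbs in $G$. If $A\subset S$ is good and $A'\subset G\cap\overline\Omega$ is compact, then $A\cup A'$ is good.

*Proof.* By splitting $A'$ into finitely many pieces, we may assume $A'\subset N$, where $(D,N)$ is a window in which both laws satisfy (G1) and (G2). Choose open sets
$$A\subset O_0\Subset O,\qquad A'\subset B_0\Subset B\Subset N,$$
with $\nu\asymp\nu'$ on $\mathcal F(O)$. Let $W\subset O\cap N$ be a neighbourhood of $\overline{O_0}\cap\partial B$ that is tame for $\mu_D$. Put
$$K=\overline B\setminus W,\qquad U=W\cup B_0\cup(O_0\cap B),\qquad V=N\setminus K.$$

The set $U\setminus W$ lies in a compact subset of $B$, while $V\setminus W\subset S\setminus B$. So Lemma 9(a) applies. Together with (G2), it gives, for nonnegative $\mathcal F(U)$-measurable $f$,
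$$\nu[f\mid\mathcal F(S\setminus K)]=\mu_D[f\mid\mathcal F(V)]\asymp\mu_D[f\mid\mathcal F(W)]=:f_W .$$
By (G1) this holds $\nu$-almost surely. The same is true for $\nu'$.

Since $W\subset O\setminus K$, for nonnegative $\mathcal F(O\setminus K)$-measurable $g$ we obtain
$$\nu[fg]\asymp\nu[f_Wg]\asymp\nu'[f_Wg]\asymp\nu'[fg].$$
By the monotone class theorem and (1), $\nu\asymp\nu'$ on $\mathcal F(U\cup(O\setminus K))$. This open set contains $O_0\cup B_0$, and hence $A\cup A'$. ∎

**Lemma 11 (singular points).** Let $z$ be a conformal coordinate centred at $p$, with the closure of $D_p=\{|z|<1\}$ contained in the chart and in $\Omega$. If $\nu$ is Gibbs in $D_p\setminus\{p\}$, then
$$\nu\asymp\mu_{D_p}\quad\text{on }\mathcal F(\{0<|z|<1/6\}),\tag{4}$$
with an absolute constant. In particular, $\nu$-almost surely no loop passes through $p$.

*Proof.* Write $\mu=\mu_{D_p}$, which is also Gibbs in $D_p\setminus\{p\}$. Fix a small $r>0$ and put $O=\{r<|z|<1/2\}$. By Lemma 10, $\nu=h\mu$ on $\mathcal F(O)$ for a bounded density $h$.

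Cover $\{2r\le|z|\le1/3\}$ by the interiors of finitely many closed discs $K_i\subset N_i\subset O$, where the $N_i$ belong to windows valid for both laws. By (G2) and (1), the two laws have the same conditional distribution on $\mathcal F(O)$ given $\mathcal F(O\setminus K_i)$. So $h$ is $\mathcal F(O\setminus K_i)$-measurable for every $i$. By Lemma 9(b), $h$ is measurable for
$$\mathcal F\big(S\setminus\{2r\le|z|\le1/3\}\big).$$

Now apply Lemma 9(a) with $W=\emptyset$. For nonnegative $\mathcal F(\{4r<|z|<1/6\})$-measurable $f$,
$$\nu[f]=\mu[hf]\asymp\mu[h]\,\mu[f]=\mu[f].$$
The constant is absolute. Indeed, in the proof of Lemma 4 we may use the circles $|z|=3r$ and $|z|=1/4$ as the separating set, and the number of squares needed does not depend on $r$. Letting $r\to0$ proves (4).

Under $\mu$, the probability that an arc in the punctured disc joins $|z|=\varepsilon$ to $|z|=r$ tends to zero as $r\to0$, for each fixed $\varepsilon$. By (4), the same holds under $\nu$. So no loop reaches $p$. ∎

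**Proposition 12.** For any finite $P\subset\Omega$, at most one law is Gibbs in $S\setminus P$.

*Proof.* Let $\nu,\nu'$ be two such laws. Choose disjoint discs $D_p$, $p\in P$, as in Lemma 11. Reweighting $\nu$ by a bounded function of the arcs in the other discs preserves the Gibbs property in $D_p\setminus\{p\}$. We can therefore apply (4) to one disc at a time. The joint law of the arcs in the smaller punctured discs is then comparable to the product of their laws under the $\mu_{D_p}$.

The same holds for $\nu'$. Since no loop meets $P$, the set $P$ is good. Then so is a compact neighbourhood of $P$, and Lemma 10 shows that $\overline\Omega$ is good. Neither law has multiple points, so $\nu\asymp\nu'$ on all Borel sets.

Let $\lambda$ be the largest number with $\nu\ge\lambda\nu'$. If $\lambda<1$, then
$$\nu''=\frac{\nu-\lambda\nu'}{1-\lambda}$$
is again a law that is Gibbs in $S\setminus P$. By what we just proved, $\nu''\ge c\nu'$ for some $c>0$. This contradicts the maximality of $\lambda$. So $\lambda=1$ and $\nu=\nu'$. ∎

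**Proof of Theorem 1.** We first check that discretizations exist. Fix $p\in S\setminus\partial\Omega$. By the Gunning–Narasimhan theorem [GN], the open Riemann surface $S\setminus\{p\}$ admits a holomorphic immersion into $\mathbb C$. Pull back a sufficiently fine critical lattice outside a shrinking neighbourhood of $p$. Fill in a small lattice cycle around $p$ by joining its vertices to $p$, and let $\Lambda_n$ be the set of vertices in $\Omega$. This is a discretization with $P\subset\{p\}$.

For any discretization, $\Gamma_n$ is tight by Lemma 6, and every subsequential limit is Gibbs off a finite set by Corollary 8. Apply Proposition 12 to the union of two such finite sets. It shows that all subsequential limits, of all discretizations, coincide. Call this law $\mathrm{CLE}_3(\Omega)$. This proves part 1.

Two different choices of $p$ show that the law is Gibbs in all of $S$. Parts 2 and 4 now follow from Lemma 6(c) and Proposition 12. Part 3 follows from part 4, because the Gibbs property is conformally invariant. ∎

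## 6. Spin correlations

We need two more planar results.

**(I4) The one-point function** [CHI1, CHI2]. Suppose uniformly bounded simply connected lattice domains of mesh $\delta$ converge to $D\ni x$ in the Carathéodory sense. Then
$$\delta^{-1/8}\,\mathbb E^+[\sigma_x]\to c_*\operatorname{rad}(x,D)^{-1/8},$$
locally uniformly in $x$. Here $\operatorname{rad}$ is the conformal radius and $c_*>0$ is a constant.

**(I5) The two-arm exponent** [W; KL, Theorem 1.1 with $q=2$, $r=1/2$]. For the critical Ising model on $\mathbb Z^2$, the probability that nearest-neighbour paths of both signs cross the annulus between radii $m$ and $n$ is $(m/n)^{5/8+o(1)}$ as $n/m\to\infty$.

**Proof of Theorem 2.** Choose small disjoint coordinate discs $B_i\Subset\Omega\setminus P$ centred at the $x_i$. Choose their radii so that, almost surely, they are not local extreme values of the coordinate distance to $x_i$ along a loop.

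Under $\mathrm{CLE}_3(\Omega)$, let $D_i$ be the component of $x_i$ in $B_i$ after removing all loops that meet $\partial B_i$. It is simply connected. Let $s_i$ be the sign on the outer side of the outermost loop in $D_i$ that surrounds $x_i$.

We first bound the probability that an interface comes close to $x_i$. Uniformly in the spins outside $B_i$,
$$\limsup_{n\to\infty}\ \mathbb P\big(\text{an interface joins }\partial B_i\text{ to }B(x_i,r)\ \big|\ \sigma_{S\setminus B_i}\big)\le Cr^{1/2}.\tag{5}$$
To see this, use Lemma 6(b) to pass to a + disc model, in a smaller disc around $x_i$. By (I1), with probability tending to one, a macroscopic interface in that model has nearest-neighbour paths of both signs running along it. Lemma 4 compares this two-arm event with the same event in the plane, and (I5) gives (5).

Now reveal the spins outside the discs. Given these, the discs are independent. In $B_i$, follow all interfaces that visit a triangle with a vertex outside $B_i$. Abort this exploration if one of them reaches $B(x_i,r)$. Let $Z_{i,n}$ be $\delta_{i,n}^{-1/8}$ times the conditional expectation of $\sigma_n(x_{i,n})$ after the exploration.

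By monotonicity and (I4), $|Z_{i,n}|\le Cr^{-1/8}$ for large $n$. Also, the conditional expectation of $Z_{i,n}$ given the spins outside the discs is bounded independently of $r$. By (5), aborted explorations contribute $O(r^{3/8})$ to that conditional expectation. So the rescaled correlation equals
$$\mathbb E\Big[\prod_iZ_{i,n}\mathbf 1_{\text{no abort in }B_i}\Big]+O(r^{3/8})\qquad\text{as }n\to\infty.$$

Suppose the exploration in $B_i$ is not aborted. Every revealed vertex is then joined to the outside of $B_i$ through revealed triangles, and no unexplored loop surrounds a revealed vertex. Hence the unrevealed component of $x_{i,n}$ is simply connected and has monochromatic boundary.

Use Theorem 1 to couple so that $\Gamma_n$ converges almost surely. The revealed set in $B_i$ converges in Hausdorff distance, so this component converges to $D_i$ in the Carathéodory sense. Its boundary sign converges to $s_i$. By (I4) and bounded convergence, for all but countably many $r$ the last expectation tends to
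$$c_*^k\ \mathbb E\Big[\prod_is_i\operatorname{rad}(x_i,D_i)^{-1/8}\,\mathbf 1_{\operatorname{dist}(x_i,\partial D_i)>r}\Big],$$
where the $i$-th conformal radius is measured in the coordinate $\psi^{(i)}$.

By (5) and conditional independence,
$$\mathbb P\big(\operatorname{dist}(x_i,\partial D_i)<r_i\text{ for all }i\big)\le C\prod_ir_i^{1/2}.$$
So $\prod_i\operatorname{rad}(x_i,D_i)^{-1/8}$ is integrable. Letting $r\to0$ shows that the limit in Theorem 2 exists and equals
$$c_*^k\ \mathbb E_{\mathrm{CLE}_3(\Omega)}\Big[\prod_{i=1}^ks_i\operatorname{rad}(x_i,D_i)^{-1/8}\Big].\tag{6}$$

Any two discretizations can be treated with the same discs $B_i$. Conformal covariance then follows from Theorem 1(3) and the transformation rule for the conformal radius. ∎
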